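# Sprinkling and nesting of random regular graphs in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of $k$-factors of a uniformly random $d$-regular graph on $n$ vertices has relative variance $O(1/d)$, uniformly in $k$ and $n$. This proves the sprinkling conjecture of Isaev, McKay, Southwell and Zhukovskii. With an additional argument for bounded degrees, it also proves the nesting conjecture of Gao, Isaev and McKay.

## 1. Introduction

Let $G(n,d)$ be a uniformly random simple $d$-regular graph on $[n]$. A *$k$-factor* is a spanning $k$-regular subgraph. All degrees of regular graphs are assumed even when $n$ is odd. Let $G(n,d_1)\oplus G(n,d_2)$ be the union of independent copies of $G(n,d_1)$ and $G(n,d_2)$, conditioned to be edge-disjoint.

Binomial random graphs can be exposed in rounds, and they increase with the edge probability. Both properties were conjectured for regular graphs.

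**Sprinkling conjecture** [11, Conjecture 1.2]. If $d_1+d_2\to\infty$, the total variation distance between $G(n,d_1)\oplus G(n,d_2)$ and $G(n,d_1+d_2)$ tends to zero.

**Nesting conjecture** [8, Conjecture 1.2]. If $d_1\le d_2$ and $(d_1,d_2)\notin\{(1,2),(n-3,n-2)\}$, there is a coupling in which $G(n,d_1)\subseteq G(n,d_2)$ with probability $1-o(1)$.

### Previous results

Isaev, McKay, Southwell and Zhukovskii [11] proved sprinkling in three ranges:

- $d_1=1$, $d_2\to\infty$ and $d_2=o(n^{1/3})$, using Gao's estimates for perfect matchings [7];
- $\min(d_1,d_2,n-d_1-d_2)\gg n/\log n$;
- $d_1^2\,(n/\min(d_2,n-d_2))^{2d_1}\le\frac13\log n$.

For even $n$ and $d_1+d_2=O(n^{1/10})$, Hollom, Lichev, Mond, Portier and Wang [10] showed that the union depends asymptotically only on $d_1+d_2$, provided both degrees grow. Adler and Haber [1] determined the second moment of the number of $k$-factors for fixed $d$.

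Nesting was known in the following ranges (see the lists in [10, 11]):

- $d_1=1$ and $d_2\ge3$;
- $n$ even, $3\le d_1\le n^{1/7}/\log n$ and $d_2\to\infty$ [7, 10];
- $d_2=d_1+1$, $d_1\to\infty$ and $d_1=o(n^{1/3})$ [7];
- $\min(d_1,d_2-d_1)\gg n/\log n$ [11];
- large, well-separated degrees, through sandwich theorems [2, 8, 9].

### New results

**Theorem 1.** There are absolute constants $C,d_0$ such that, for $d_0\le d\le n-1$ and $0\le k\le d$, the number $Y$ of $k$-factors of $G(n,d)$ satisfies
$$\operatorname{Var}Y\le \frac Cd\,(\mathbb EY)^2 .$$

**Theorem 2.** For $1\le d_1+d_2\le n-1$,
$$d_{TV}\big(G(n,d_1)\oplus G(n,d_2),\,G(n,d_1+d_2)\big)\le \frac{C}{\sqrt{d_1+d_2}}.$$
In particular, the sprinkling conjecture holds.

**Theorem 3.** The nesting conjecture holds.

As observed in [11], Theorem 2 also implies Conjecture 1.1 of that paper by complementation. The bound in Theorem 1 is probably not optimal: for $k=1$ and slowly growing $d$, the relative variance is asymptotic to $1/(6d^3)$ [7].

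### Method

Kargin [12] wrote Chebyshev eigenvalue statistics as sums over closed non-backtracking paths. The covariance for two overlapping sign matrices then becomes a count of cycles in their overlap. Each step costs a fixed overlap factor, and lengths one and two contribute nothing.

Our expansion for $Y$ has a similar shape. The overlapping objects here are two $k$-factors of one graph. We bound $\operatorname{Var}Y$ by a sum over non-backtracking paths of vertex *pairs*, used by both factors and stopped when they close a cycle. Each step costs $O(1/d)$, and a cycle needs at least three pairs.

The expansion starts from a Poincaré inequality (Section 2). It is set up in Section 3 and estimated in Sections 4–7. Section 8 treats bounded degrees by reweighting short cycles.

Throughout, $C,c$ denote positive absolute constants that may change from line to line.

## 2. A Poincaré inequality

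Let $\mathcal G$ be the set of $d$-regular graphs on $[n]$, with counting measure. A *single* of a pair $P=\{a,b\}$ is a vertex outside $P$ adjacent to exactly one of $a,b$. When $\deg a=\deg b$, each has half of the singles. The *$P$-fibre* of a graph consists of all graphs obtained by redistributing the singles equally between $a$ and $b$.

Let $E_P$ average over $P$-fibres, and put $h_P=I-E_P$. Both are orthogonal projections.

**Proposition 4.** For large $n$, every $d$ and every $f:\mathcal G\to\mathbb R$,
$$\|f-\mathbb Ef\|^2\le \frac Cn\sum_P\|h_Pf\|^2 .$$

We use Caputo's reduction to triples [3] and the three-row harmonic decomposition of Fu, Qin and Wang [6]. For binary matrices with arbitrary margins, [6] gives constant $1$ in place of $C/n$. We need a strict improvement of their three-row bound for equal row sums. Related work includes the sharp inequality for sparse regular bipartite graphs [15] and the announced polynomial mixing bound for simple graphs [14]. No result of these papers is assumed.

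**Lemma 5.** Consider a uniform three-row $0/1$ matrix with equal row sums, $\alpha$ prescribed columns of sum one and $\beta$ prescribed columns of sum two. Let $\mathcal Kg=\mathbb E[g(\text{row }2)\mid\text{row }1]$. On mean-zero functions, the spectrum of $\mathcal K$ lies in $[-\frac12,\frac12]$. Unless $(\alpha,\beta)=(2,2)$, it lies in $[-\frac12,\frac5{12}]$.

*Proof.* By complementation, assume $\alpha=\beta+3r$ with $r\ge0$ an integer. Assign each sum-one column to the row containing its $1$, and each sum-two column to the row containing its $0$. A row is described by its two sets $A,B$ of assigned columns, with $|A|=|B|+r$.

Condition on row 1, and put $x=|B_1|$, $t=\beta-x$ and $u=t+r$. Among the $2u$ columns not assigned to row 1, row 2 has its ones in a uniform $u$-subset. Thus $y=|B_2|$ has the hypergeometric law
$$\pi_t(y)\propto\omega(y)\omega(t-y),\qquad \omega(y)=\frac1{y!(y+r)!}.$$
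Its mean is $t/2$ and its variance is $v_t=\frac{t(t+2r)}{4(2u-1)}\le t/4$. The ratio $\pi_{t+1}(y)/\pi_t(y)$ increases in $y$.

We use the following consequence of monotone coupling.

$(*)$ Suppose a Markov kernel on an integer interval has stochastically monotone rows whose consecutive means differ by at most $3/4$. Then it contracts Lipschitz constants by $3/4$, so each eigenvalue is $1$ or has modulus at most $3/4$.

Let $\varphi(A)=\prod_{l=1}^i(1_{p_l\in A}-1_{q_l\in A})$, with all $p_l,q_l$ distinct. Let $\psi(B)$ be a similar product of $j$ factors. The functions $g(|B|)\varphi(A)\psi(B)$ span all functions of a row [4].

If row 1 is assigned both or neither of $p_l,q_l$, the conditional expectation of such a function of row 2 vanishes, by antisymmetry. It follows that
$$\mathcal K(g\varphi\psi)=(-1)^{i+j}(\mathcal K_{ij}g)\,\varphi\psi,\qquad
\mathcal K_{ij}(x,y)=\pi_t(y)\frac{(y+r)_i\,(y)_j}{(t+2r)_i\,(t)_j}.$$
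Here $(\cdot)_i$ is a falling factorial, and $x,y$ range over the interval of sizes on which $\varphi\psi\not\equiv0$. A row sum of $\mathcal K_{ij}$ is the probability that $i$ specified sum-one columns and $j$ specified sum-two columns are assigned to row 2. It suffices to bound the eigenvalues of each $(-1)^{i+j}\mathcal K_{ij}$.

*Case $\max(i,j)\ge2$.* The row sums are at most $\frac{u-1}{2(2u-1)}\le\frac14$.

*Case $i=j=1$.* The row sum is $\frac u{2(2u-1)}$. This is at most $1/3$ unless $u=1$. In that case it is $1/2$, with $r=0$, $x=\beta-1$ and $y=1$. If $r=0$ and $\beta>2$, conjugate by the diagonal matrix with entry $5/4$ at $\beta-1$ and $1$ elsewhere. All row sums become at most $5/12$.

*Case $i+j=1$.* The kernel $2\mathcal K_{ij}$ is Markov, and its rows increase stochastically in $t$ by the likelihood-ratio property. For $j=1$ and $i=1$ their means are, respectively,
$$\frac t2+\frac{t+2r}{2(2u-1)}\qquad\text{and}\qquad \frac t2+\frac{t}{2(2u-1)}.$$
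The first correction to $t/2$ decreases in $t$. The second equals the first when $r=0$, and lies in $[0,1/4)$ otherwise. By $(*)$, each eigenvalue of $-\mathcal K_{ij}$ is $-1/2$ or has modulus at most $3/8$.

*Case $i=j=0$.* For $t\ge1$, set $\theta(y)=\frac12+\frac{t-1-2y}{2(2u-1)}$. If $y+z=t$, then
$$y(y+r)\theta(y-1)+z(z+r)(1-\theta(y))=\frac{ut(t+2r)}{2(2u-1)},$$
which does not depend on $y$. Hence $\pi_t$ is obtained by sampling $y$ from $\pi_{t-1}$ and adding $1$ with probability $\theta(y)$. With $Q_t(y)=2\theta(y)\pi_{t-1}(y)$, this gives
$$\mathcal K_{00}g(x+1)-\mathcal K_{00}g(x)=-\frac12\sum_yQ_t(y)\,(g(y+1)-g(y)).$$
The probability laws $Q_t(y)\propto(3t+2r-2-2y)\pi_{t-1}(y)$ increase in likelihood ratio. Their means are $\frac{t-1}2-\frac{2v_{t-1}}{2u-1}$, where the subtracted term lies in $[0,1/4)$. By $(*)$, a nonconstant eigenfunction of $\mathcal K_{00}$ has eigenvalue $-1/2$ or of modulus at most $3/8$. ∎

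*Proof of Proposition 4.* By complementation, assume $d\le(n-1)/2$. Put $\mathcal L=\sum_Ph_P$. Two-edge switchings connect $\mathcal G$, so the kernel of $\mathcal L$ consists of the constants. It suffices to prove $\mathcal L^2\succeq cn\mathcal L$.

For a triple $T$ of vertices, let $\mathcal L_T=\sum_{P\subset T}h_P$. Then
$$\mathcal L^2=\mathcal L+\sum_T(\mathcal L_T^2-\mathcal L_T)+\sum_{P\cap P'=\emptyset}h_Ph_{P'}.\tag{1}$$

*Triples.* Fix the edges not meeting $T$, the number of neighbours in $T$ of each outside vertex, and the number of edges inside $T$. What remains is a matrix as in Lemma 5. A lone internal edge is encoded by a sum-two column marking its ends. Two internal edges are encoded by a sum-one column marking their common end.

For $P\subset T$, the operator $E_P$ is conditional expectation given the third row. The nonzero eigenvalues of the sum of these three projections are those of their block Gram matrix, which has $I$ on the diagonal and $\mathcal K$ elsewhere. They therefore have the form $1+2\kappa$ or $1-\kappa$, with $\kappa$ an eigenvalue of $\mathcal K$. Lemma 5 gives $\mathcal L_T^2-\mathcal L_T\succeq\frac16\mathcal L_T$, except when $(\alpha,\beta)=(2,2)$, where the lower bound is $0$.

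Fix a graph and a pair $P=\{a,b\}$ with a nontrivial fibre. We count the vertices $v$ for which $P\cup\{v\}$ is exceptional.

- If $d\ge18$, such a $v$ has at least $d-6$ common neighbours with $a$. There are at most $d(d-1)/(d-6)\le3n/4$ of them.
- If $d<18$, such a $v$ is within distance two of $P$. Otherwise both sum-two columns would have their ones in rows $a,b$, and $P$ would have no singles. There are $O(1)$ such $v$.

The second term of (1) is therefore at least $\frac n{30}\mathcal L$.

*Disjoint pairs.* Let $P=\{a,b\}$ and $P'=\{a',b'\}$. Fix the edges inside each pair, the edges meeting neither pair, the number of neighbours of every outside vertex in each pair, and the number of edges between $P$ and $P'$.

A state consists of the $2\times2$ block between $P$ and $P'$ and two allocations of outside singles. Given the block, these allocations are independent. Let $\Pi,\Pi'$ average over the respective allocations. Both commute with $E_P$ and $E_{P'}$, and $E_PE_{P'}=E_P\Pi\Pi'E_{P'}$. So $E_PE_{P'}=0$, and hence $h_Ph_{P'}\succeq0$, on the orthogonal complement of the functions of the block.

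Consider functions of the block. The cases of zero or four edges are trivial. With one or three edges, $E_P$ and $E_{P'}$ independently resample the two ends of the unique edge or non-edge, so they commute.

With two edges, the states are two matchings $M_1,M_2$ and the stars $D_v$ centred at $v\in P\cup P'$. Identify states with their indicators. The range of $h_P$ is spanned by $M_1-M_2$, $D_a-D_b$, and the mean-zero combination $\phi$ of $M_1+M_2$ and $D_a+D_b$. The last two vectors are absent if these stars are infeasible. The range of $h_{P'}$ has the analogous basis, with third vector $\phi'$. The only distinct non-orthogonal vectors in these lists are $\phi$ and $\phi'$.

Let $Q_{P,P'}$ project onto the span of all the vectors $\phi$, over all choices of the fixed data. We have shown that
$$\langle h_Pf,h_{P'}f\rangle\ge-\tfrac12\|Q_{P,P'}f\|^2-\tfrac12\|Q_{P',P}f\|^2 .$$

Encode a $P$-fibre with $2u$ singles by signs $\sigma_w$ of sum zero. On this fibre, $\phi$ vanishes unless $a',b'$ are singles, and then it is a multiple of $\sigma_{a'}\sigma_{b'}+1/(2u-1)$. These functions vanish if $u=1$. For $u\ge2$ their variances are at least $8/9$. Their covariances are $O(1/u)$ for index pairs sharing one element, and $O(1/u^2)$ for disjoint index pairs. Their normalized Gram matrix thus has bounded absolute row sums, and
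$$\sum_{P'}\|Q_{P,P'}f\|^2\le C\|h_Pf\|^2.$$
The last term of (1) is at least $-C\mathcal L$, which completes the proof. ∎

## 3. The path expansion

In Sections 3–6 we assume $1\le k\le d/2$ and $d_0\le d\le n-2$. This suffices for Theorem 1, because the complement of a $k$-factor is a $(d-k)$-factor and the omitted cases have constant $Y$. Put
$$\lambda=\frac kd,\quad p=\frac d{n-1},\quad K=\frac{kn}2,\quad \bar d=\min(d,n-1-d),\quad M=\Big\lceil \frac{7\log n}{\log d}\Big\rceil .$$
Note that $M=O(\log n)$ and $Md\le8n$. We will choose small absolute constants $\delta$ and $\varepsilon$, then a large $k_0$, and finally a large $d_0$.

Let $\Omega$ be the set of triples $(G,F_1,F_2)$ in which $G\in\mathcal G$ and $F_1,F_2$ are $k$-factors of $G$. Thus $|\Omega|=\|Y\|^2$.

A *double path* is a sequence $\gamma=(a_1,b_1,\dots,a_m,b_m)$ of distinct vertices. Write $P_j=\{a_j,b_j\}$. Let $R(\gamma)$ consist of the edges $a_ja_{j+1}$ and $b_jb_{j+1}$ for $j<m$. Let $\mathcal H_\gamma$ be the set of graphs $H$ such that:

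- $H$ has no edge between consecutive pairs, and $H\cup R(\gamma)$ is $d$-regular;
- $H$ has no edge between $P_i$ and $P_j$ for $i<j<m$.

Call $H$ *closed* if it has an edge from $P_m$ to an earlier pair, and *open* otherwise. Closed graphs require $m\ge3$. For $j<m$, let $u_j(H)$ be one plus half the number of singles of $P_j$ in $H$.

Let $\Phi_H=\prod_{vw\in H}(1+x_vx_w)$. Define
$$g_\gamma(H)=[x_1^k\cdots x_n^k]\ \Phi_H\prod_{j<m}(x_{a_j}-x_{b_j})(x_{a_{j+1}}-x_{b_{j+1}}),$$
$$S_m=\sum_\gamma\sum_{H\in\mathcal H_\gamma}\frac{g_\gamma(H)^2}{u_1(H)\cdots u_{m-1}(H)},$$
where $\gamma$ runs over double paths with $m$ pairs. Let $S_m^{\rm cl}$ be the part of $S_m$ with $H$ closed.

**Lemma 6.** $\displaystyle\sum_P\|h_PY\|^2\le\sum_{m=3}^{M-1}S_m^{\rm cl}+S_M$.

*Proof.* The Laplacian of the Johnson graph on the $u$-subsets of a $2u$-set has spectral gap $2u$. Thus a function $f$ on these subsets, with mean $\bar f$, satisfies
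$$\sum_A(f(A)-\bar f)^2\le\frac1{4u}\sum_A\sum_{w\in A,\,w'\notin A}\big(f(A)-f(A-w+w')\big)^2.\tag{2}$$
We also have the identity
$$(1+x_ax_w)(1+x_bx_{w'})-(1+x_ax_{w'})(1+x_bx_w)=(x_a-x_b)(x_w-x_{w'}).\tag{3}$$

Let $m\ge2$ and let $H$ be open. The singles of $P_m$ lie outside $\gamma$. The $P_m$-fibre of $H$ consists of open graphs, and $u_1,\dots,u_{m-1}$ are constant on it. Exchanging $a_m$ and $b_m$ preserves the fibre and changes the sign of $g_\gamma$, so $g_\gamma$ has mean zero on the fibre.

Apply (2). By (3), the difference indexed by $w,w'$ is $g_{\gamma'}(H')$, where $\gamma'=(\gamma,w,w')$ and $H'=H-a_mw-b_mw'\in\mathcal H_{\gamma'}$. Also $u=u_m(H')$. Hence $S_m-S_m^{\rm cl}\le S_{m+1}$.

For $m=1$ we have $g_\gamma=Y$, and the same argument gives $\sum_P\|h_PY\|^2\le S_2$. Now iterate. ∎

To estimate $S_m$, let $Y_\gamma(G)$ count the $k$-factors of $G$ containing exactly one of $a_ja_{j+1}$ and $b_jb_{j+1}$ for every $j<m$. Put
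$$N_m=\sum_\gamma\sum_{H\in\mathcal H_\gamma}Y_\gamma(H\cup R(\gamma))^2,$$
and let $N_m^{\rm cl}$ be the part with $H$ closed. Thus $N_m$ counts double paths used by both factors, summed over $\Omega$.

## 4. Three estimates

Let $\xi_w\in\{-1,0,1\}^3$ be a finite family of vectors, and let $\sigma_w$ be independent uniform signs. Write $\rho$ for the law of $\sum_w\sigma_w\xi_w$, and $\rho_W$ for the law of the sum over $w\in W$. Put $\nabla_if(z)=f(z+2e_i)-f(z)$.

**Lemma 8.** Suppose $\rho(z)>0$ and $\|z\|_\infty\le B$. With constants depending only on $B$:

(a) $\rho(z)\ge c\|\rho\|_\infty$.

(b) If an event $\mathcal A$ depends only on the signs in $W$, then $\mathbb P(\mathcal A\mid\sum\sigma_w\xi_w=z)\le C(2|W|+1)^3\,\mathbb P(\mathcal A)$.

(c) If three vectors $\xi,\xi+e_2,\xi+e_3$ each occur at least $s\ge8$ times, then $\|\nabla_2^r\nabla_3^r\rho\|_\infty\le Cs^{-r}\rho(z)$ for $r=1,2$.

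*Proof.* (a) Fix $z$ and the parities of the 27 multiplicities. By Dickson's lemma, the multiplicity vectors for which $\rho(z)>0$ have finitely many coordinatewise minimal elements. Our family is therefore the union of a bounded subfamily that can sum to $z$ and a subfamily $W$ with even multiplicities. The law $\rho_W$ is the convolution square of a symmetric law, so it is largest at $0$. Hence $\rho(z)\ge c\rho_W(0)\ge c\|\rho\|_\infty$.

(b) The joint probability is at most $\mathbb P(\mathcal A)\|\rho_{W^c}\|_\infty$. Also
$$\|\rho\|_\infty\ge\|\rho_W\|_\infty\|\rho_{W^c}\|_\infty\ge(2|W|+1)^{-3}\|\rho_{W^c}\|_\infty.$$
Apply (a).

(c) Take $2r$ disjoint groups, each containing $\lfloor s/8\rfloor$ copies of each of the three vectors. Translation by twice any of these vectors changes the law of a group by $O(s^{-1/2})$ in $\ell^1$, as for a binomial law. The same then holds for translation by $2e_2$ or $2e_3$. Let $W$ be the union of the groups. Applying one difference operator to each group gives the bound $Cs^{-r}\|\rho_{W^c}\|_\infty$.

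At least half the copies of every vector lie in $W^c$. For $h/2\le h'\le h$, the law of a sum of $h'$ signs is pointwise at most a constant times a translate of the law for $h$ signs. Indeed, for equal parities the ratio is largest at the centre, and adding one sign handles unequal parities. Thus $\|\rho_{W^c}\|_\infty\le C\|\rho\|_\infty$, and (a) applies. ∎

Given a colouring of the edges of $K_n$, *flipping $(a,b)$ at $w$* means exchanging the colours of $aw$ and $bw$. Independent fair flips produce a uniform element of the orbit under such flips.

Put $\Lambda=\lambda^{-K}(1-\lambda)^{-(dn/2-K)}$. Then $Y(G)\le\binom{dn/2}{K}\le\Lambda$ for every $G$.

**Lemma 9.** $\mathbb EY\ge d^{-Cn}\Lambda$.

*Proof.* Consider the three-colourings of $K_n$ with average colour degrees $(s_1,s_2,s_3)=(k,d-k,n-1-d)$. There are at least $|\mathcal G|\binom{dn/2}K$ of them. Let $\nu(D)$ count those with colour-degree matrix $D$, and put $\Psi(D)=\sum_{v,i}(D_{vi}-s_i)^2$.

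Each colour degree is hypergeometric with variance at most $d$. So at least half the colourings have $\Psi\le6nd$. There are at most $\binom{dn+n}{n}^2\le d^{Cn}$ matrices $D$. Hence some $D$ with $\Psi(D)\le6nd$ has $\nu(D)\ge d^{-Cn}|\mathcal G|\Lambda$.

If $\Psi(D)>0$, take the colour contributing most to $\Psi$. Choose vertices $a,b$ of largest and smallest degree in it. Their degree difference $\Delta$ satisfies $\Delta\ge2$ and $\Delta^2\ge\Psi/(3n)$.

Every orbit under flips of $(a,b)$ contains a colouring in which $a,b$ differ by at most one in each colour degree. To see this, view the colour pairs of $(aw,bw)$ as edges of a multigraph on the three colours, and orient it with all in- and out-degrees differing by at most one.

By Lemma 8(a), one of the at most 27 resulting matrices $D'$ has $\nu(D')\ge c\nu(D)$. Passing to $D'$ decreases $\Psi$ by at least $(\Delta^2-1)/2\ge\max(1,\Psi/(8n))$. After $O(n\log d)$ such steps we reach $\Psi=0$, where $\nu=|\mathcal G|\,\mathbb EY$. ∎

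For graphs $F_1,F_2\subseteq H$, give non-edges of $H$ the colour $\varnothing$. Give an edge the colour $00$, $10$, $01$ or $11$ according to its membership in $F_1,F_2$. Call a vertex *typical* if it meets:

- at least $k/8$ edges of colour $10$;
- at least $d/8$ edges of colour $00$;
- in the case $\lambda>\delta$, at least $\delta^2d/2$ edges of colour $11$.

**Lemma 10.** Let $k\ge k_0$, and let $F_1$ be a $k$-factor of $G\in\mathcal G$. At most $e^{-n}\,\mathbb EY$ subgraphs $F_2\subseteq G$ with at most $K$ edges produce $n/100$ or more atypical vertices.

*Proof.* Put each edge of $G$ in $F_2$ independently with probability $\lambda$. By binomial tail bounds, a given vertex is atypical with probability at most
$$q=\lambda^{k/4}+e^{-d/32}+e^{-\delta^2d/8}.$$
Since $\lambda^{k/4}\le\max(d^{-k_0/8},2^{-\sqrt d/4})$, we can make $q$ smaller than any prescribed power of $1/d$.

Finner's inequality [5] states that $\mathbb E\prod f_v\le\prod\|f_v\|_2$ if each independent variable affects at most two of the functions $f_v$. So the probability of at least $n/100$ atypical vertices is at most $2^nq^{n/200}$. Every subgraph with at most $K$ edges has probability at least $1/\Lambda$. Lemma 9 finishes the proof. ∎

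## 5. Cancellation along a path

Put $\kappa_3=1$, and $\kappa_m=k$ for $m\ge4$.

**Proposition 11.** For $3\le m\le M$,
$$S_m\le\kappa_m\Big(\frac C{k^2\bar d}\Big)^{m-1}N_m+e^{-n/2}|\Omega| .$$
The same holds with $S_m^{\rm cl}$ and $N_m^{\rm cl}$.

*Proof.* Fix $\gamma$. Call its vertices *special* and the others *ordinary*. Let $H$ range over $\mathcal H_\gamma$, or over its closed members. No flip used below changes a pair of special vertices, so both cases are treated together.

**Step 1: a positive majorant.** The polynomial multiplying $\Phi_H$ in $g_\gamma$ is $\prod_j(x_{a_j}-x_{b_j})^{r_j}$, where $r_1=r_m=1$ and the other $r_j$ equal $2$. Write $g_\gamma(H)=\sum_{F\subseteq H}\chi(F)$. The coefficient $\chi(F)$ vanishes unless ordinary vertices have $F$-degree $k$ and
$$\deg_Fa_j=k-r_j+l_j,\qquad\deg_Fb_j=k-l_j\qquad(0\le l_j\le r_j).$$
In that case $\chi(F)=\prod_j(-1)^{l_j}\binom{r_j}{l_j}$.

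Let $\mathbb M$ be the measure giving $(H,F_1,F_2)$ mass $|\chi(F_1)\chi(F_2)|$. Its total mass is $|\mathbb M|=\sum_H\bar g_\gamma(H)^2$, where $\bar g_\gamma$ is defined like $g_\gamma$ with plus signs. We have
$$(x_a+x_b)(x_w+x_{w'})=(x_ax_w+x_bx_{w'})+(x_ax_{w'}+x_bx_w).$$
Consequently $\bar g_\gamma(H)=\sum_{\gamma'}Y_{\gamma'}(H\cup R(\gamma'))$, where $\gamma'$ runs over the $2^{m-1}$ reorderings within $P_2,\dots,P_m$. By Cauchy–Schwarz,
$$\sum_\gamma|\mathbb M|\le4^{m-1}N_m,\tag{4}$$
and likewise in the closed case.

Call a triple *wild* if $k\ge k_0$ and at least $n/100$ ordinary vertices are atypical. Any $(H,F_1)$ with $\chi(F_1)\ne0$ extends, using edges of some $R(\gamma')$, to a regular graph with a $k$-factor. This changes no colour at an ordinary vertex. Lemma 10 gives
$$\mathbb M(\text{wild})\le2^me^{-n}\,\mathbb EY\sum_H\bar g_\gamma(H)\le4^me^{-n}|\Omega|.\tag{5}$$

**Step 2: local tests.** We test each index $j<m$, and also $j=m$ when $m=3$. A test has a colour set $\mathcal C$, a size $s$ and a set $T$ of ordinary vertices. It *passes* if $a_jw$ has colour in $\mathcal C$ for at least $s/800$ vertices $w\in T$.

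- The first test has $s=\bar d$. Here $\mathcal C$ consists of the four edge colours if $d=\bar d$, and $\mathcal C=\{\varnothing\}$ otherwise. The set $T$ consists of the ordinary $w$ for which $b_jw$ has colour outside $\mathcal C$.
- If $k\ge k_0$, there are three further tests, with $(\mathcal C,s)=(\{00\},d)$, $(\{10\},k)$ and $(\{01\},k)$. For these, partition the ordinary vertices $w$ by the colour of $b_jw$. Let $T$ be the largest class, breaking ties by a fixed rule.

In all cases $|T|\ge n/6$. Every ordinary vertex has $\mathcal C$-degree at most $s$. In the first test this degree is exactly $s$. In the others it is at least $s/8$ at typical ordinary vertices, whose $10$- and $01$-degrees are equal.

**Step 3: passed tests give cancellation.** We claim that
$$\sum_H\frac{g_\gamma(H)^2}{\prod_{j<m}u_j}\le\kappa_m\Big(\frac C{k^2\bar d}\Big)^{m-1}\int\prod_{j\text{ tested}}\Big(1+\sum_{\text{tests failed at }j}s^3\Big)\,d\mathbb M.\tag{6}$$

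Expand the square as a sum over triples $(H,F_1,F_2)$. Group the triples into orbits under flips of all the pairs $(a_j,b_j)$ at ordinary vertices. Give weight zero to triples with incorrect $H$-degrees. Each $u_j$ is constant on an orbit. The orbit averages of both the signed weight and its absolute value factor over $j$.

To describe the $j$th factor, encode $\varnothing$ by $(0,0,0)$ and the colour $f_1f_2$ by $(1,f_1,f_2)$. For ordinary $w$, let $\xi_w$ be the code of $a_jw$ minus the code of $b_jw$. With $r=r_j$, the signed factor is
$$\sum_{l,l'=0}^r(-1)^{l+l'}\binom rl\binom r{l'}\,\rho\big((0,2l-r,2l'-r)-o_j\big).\tag{7}$$
The offset $o_j$ comes from edges between $P_j$ and other special vertices. It is bounded for tested $j$, because at most one other pair is joined to $P_j$ in $H$.

The unsigned factor is (7) without the signs, and it always bounds the absolute value of (7). Suppose some member of the orbit passes the three further tests at $j$. Since $b_jw$ has constant colour on $T$, three vectors $\xi,\xi+e_2,\xi+e_3$ each occur at least $k/800$ times. Expression (7) is a value of $\nabla_2^r\nabla_3^r\rho$. By Lemma 8(c), its absolute value is then at most $Ck^{-r}$ times the unsigned factor. If $k<k_0$, this bound holds trivially.

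For $j<m$, passing the first test gives $u_j\ge\bar d/1600$, and we always have $u_j\ge1$. So failure of the first test loses a factor at most $\bar d$. Failure among the other tests loses at most $k^2$. The total loss at $j$ is at most $s^3$ for the largest failed size $s$.

Finally, $\sum_jr_j=2(m-1)$, and leaving $j=m$ untested costs a factor $k$. This proves (6).

**Step 4: failures are rare.** Fix a test at $j$. Let $\mathcal A$ be an event determined by tests at other indices. We claim that
$$\mathbb M(\mathcal A\cap\{\text{fail}\})\le Ce^{-cs}\,\mathbb M(\mathcal A)+\mathbb M(\text{wild}).\tag{8}$$

In a non-wild triple, the $\mathcal C$-degrees of the vertices of $T$ sum to at least $ns/56$. Pairs meeting special vertices contribute at most $2m(s+2)$. Hence at least $n/200$ ordinary vertices have at least $s/200$ $\mathcal C$-neighbours in $T$. Since $md\le8n$, at least $n/400$ of them also have at most $6400$ special neighbours in $H$. Call these vertices *helpers*.

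Fix an ordinary vertex $v$. Consider an orbit under flips of $(a_j,v)$ at ordinary vertices other than $v$, and suppose $v$ is a helper in some member of positive mass. These flips preserve $\mathcal A$ and $T$.

On this orbit, $\mathbb M$ is proportional to the law of independent fair flips conditioned on $v$ having $(H,F_1,F_2)$-degrees $(d,k,k)$. This condition has the form $\sum\sigma_w\xi_w=z$ with $z$ bounded. Indeed, $a_j$ has degrees $(d,k,k)+O(1)$, and only $O(1)$ edges at $a_j$ or $v$ are excluded from the flips.

Let $W$ be the set of $w\in T\setminus\{v\}$ for which $a_jw$ or $vw$ has colour in $\mathcal C$. This set is constant on the orbit, and $|W|\ge s/200$. Under independent flips, each $w\in W$ becomes a $\mathcal C$-neighbour of $a_j$ with probability at least $1/2$. Failure requires that fewer than $|W|/4$ do so. By Hoeffding's inequality and Lemma 8(b), the conditional probability of failure is at most
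$$C(2|W|+1)^3e^{-|W|/8}\le Ce^{-cs}.$$
Summing over orbits and over $v$, and dividing by $n/400$, proves (8).

Now expand the product in (6) and apply (8) successively. Since $s^3e^{-cs}$ is bounded, the integral is at most $C^m|\mathbb M|+n^{O(m)}\mathbb M(\text{wild})$. Sum over $\gamma$, and use (4), (5) and $m=O(\log n)$. ∎

## 6. Counting paths used by both factors

**Proposition 12.** For $3\le m\le M$,
$$N_m\le n^2(C\lambda^2\bar d^{\,2})^{m-1}|\Omega|,\qquad N_m^{\rm cl}\le nmd\,(C\lambda^2\bar d^{\,2})^{m-1}|\Omega| .$$

We use the classical switching method; see [16]. We also use the enumeration of regular graphs due to McKay and Wormald and to Liebenau and Wormald [13]. Uniformly for $1\le h\le n-2$, with $\pi=h/(n-1)$, the number of $h$-regular graphs is
$$(\sqrt2e^{1/4}+o(1))\big(\pi^\pi(1-\pi)^{1-\pi}\big)^{\binom n2}\binom{n-1}h^n.$$
In particular, there are at least $(cn/k)^K$ $k$-regular graphs. Also, a binomial random graph of density $p$ is $d$-regular with probability at least $cn^{-n}$.

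### The case $d\le\varepsilon n$

Here $\bar d=d$. Let $E_0$ be a graph with at most $2M$ edges and maximum degree at most $3$, and let $E_1,E_2\subseteq E_0$. Let $X(E_0,E_1,E_2)$ be the proportion of triples in $\Omega$ with $E_0\subseteq G$, $E_1\subseteq F_1$ and $E_2\subseteq F_2$. We prove
$$X(E_0,E_1,E_2)\le(Cp)^{|E_0|}(C\lambda)^{|E_1|+|E_2|}+e^{-cn}.\tag{9}$$

This implies the proposition. There are at most $n^{2m}$ choices of $\gamma$ and $4^{m-1}$ choices of $E_1,E_2$, each containing one edge from every step. Take $E_0=R(\gamma)$, adding one of at most $4m$ closing edges for $N_m^{\rm cl}$. The exponential error is absorbed because $m=O(\log n)$.

**Subcase $\lambda\le\delta$.** Let $Z(J)$ count the graphs in $\mathcal G$ containing $J$. If $J$ has maximum degree at most $d/2$ and $vx\notin J$, then
$$cp\,Z(J)\le Z(J+vx)\le Cp\,Z(J).\tag{10}$$
To prove this, switch edges $vx,yz,y'z'$ of $G\setminus J$ to non-edges $vy,xy',zz'$, on six distinct vertices. There are at least $nd/2$ oriented edges in $G\setminus J$, and each adjacency restriction excludes $O(d^2)$ of them. So a graph containing $vx$ has $\Theta(n^2d^2)$ switchings, and a graph not containing it has $\Theta(nd^3)$ inverse switchings. The constants do not depend on $\delta$ or $\varepsilon$ once these are small.

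Next we show that the factors rarely share half their edges. Fix $F_1$. By (10),
$$\sum_{F_2}Z(F_1\cup F_2)\ge(cn/k)^K(cp)^KZ(F_1)\ge(c/\lambda)^KZ(F_1).$$
There are at most $2^K$ choices of $F_1\cap F_2$. Each determines the degrees $t_v$ and the size $s$ of $F_2\setminus F_1$. The number of graphs with these degrees is at most
$$\frac{(kn)^s}{\prod_v t_v!}\le(n/k)^se^{kn},$$
since $k^t/t!\le e^k$. By (10), the terms with $s\le K/2$ contribute at most $C^K\lambda^{-K/2}Z(F_1)$. For small $\delta$, all but a proportion $e^{-K}$ of $\Omega$ therefore have $|F_2\setminus F_1|>K/2$.

Take such a pair $(F_1,F_2)$ with $E_i\subseteq F_i$, and let $e=vx\in E_2$. Put $J=F_1\cup F_2\cup E_0$, whose maximum degree is at most $2k+3\le d/2$. Choose an oriented edge $zz'\in F_2\setminus(F_1\cup E_0)$, disjoint from $e$, with $vz,xz'\notin J$. There are at least $K-O(M+k^2)\ge K/2$ choices.

In $F_2$, replace $vx,zz'$ by $vz,xz'$. By (10), this multiplies $Z(J)$ by at least $cp$. There are at most $k^2$ inverse choices. Since $k^2/(Kp)=O(\lambda)$,
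$$X(E_0,E_1,E_2)\le C\lambda\,X(E_0,E_1,E_2-e)+e^{-K}.\tag{11}$$
The same holds with the two factors exchanged.

Write $X(E_0)=X(E_0,\emptyset,\emptyset)$. For $e\in E_0$, split according to whether $e\in F_1\cup F_2$. Then (10) and (11) give
$$X(E_0)\le Cp\,X(E_0-e)+2C\lambda X(E_0)+2e^{-K}.$$
For small $\delta$ the middle term can be absorbed on the left. Iterating this inequality and (11) proves (9). This fixes $\delta$.

**Subcase $\lambda>\delta$.** It suffices to bound $X(E_0)$. By Lemma 10, all but a proportion $e^{-n}$ of $\Omega$ have at least $\delta^2nd/3$ oriented edges of each of the four edge colours.

Given $e=vx\in E_0$, choose an oriented edge $zz'\notin E_0$ of the same colour, disjoint from $e$, with $vz,xz'\notin G$. If $\varepsilon$ is small relative to $\delta^2$, there are at least $\delta^2nd/4$ choices. Replace $vx,zz'$ by $vz,xz'$ in that colour. There are at most $d^2$ inverse choices. Thus $X(E_0)\le Cp\,X(E_0-e)+e^{-n}$, which proves (9).

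### The case $d>\varepsilon n$

Here $M\le8$, and it suffices to bound $N_m$. A given $G$ equals $H\cup R(\gamma)$, with $H\in\mathcal H_\gamma$, for at most $n^2\bar d^{\,2(m-1)}$ double paths. Indeed, each new vertex is adjacent to one specified member of the preceding pair and not to the other.

Put $\zeta=\varepsilon^3/16$. If $\lambda\ge\zeta$, the bound $Y_\gamma\le Y$ suffices. Assume $\lambda<\zeta$.

Call $G$ *uniform* if $|e_G(A,B)-p|A||B||\le\zeta n^2$ for all vertex sets $A,B$, where $e_G$ counts ordered adjacent pairs. By Hoeffding's inequality and the lower bound on the probability of regularity, a proportion at most $e^{-cn^2}$ of $\mathcal G$ is not uniform. Lemma 9 gives $Y\le d^{Cn}\mathbb EY$. So these graphs contribute at most $e^{-cn^2}|\Omega|$ to $N_m$.

Let $G$ be uniform. Let $F$ be a $k$-factor containing a given set $E$ of at most eight edges, and let $vx\in E$. We count sequences $(y,z,z',y')$ with
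$$vy,\ xy',\ zz'\in G\setminus F,\qquad yz,\ y'z'\in F.$$
The number of choices of $y$, as a function of $z$, lies in $[0,k]$ and has sum $k(d-k)$. The same holds for $y'$ and $z'$. By uniformity, the number of sequences is at least
$$pk^2(d-k)^2-\zeta k^2n^2-k^3n\ge2\zeta k^2n^2.$$
Only $O(k^2n)$ of them repeat a vertex or contain a vertex of $E$.

Each remaining sequence gives an alternating six-cycle through $vx$. Switching along it produces a factor containing $E-vx$, and there are at most $k^3n$ inverse choices. So requiring one more edge of $E$ costs a factor at most $Ck/n\le C\lambda$. Hence $Y_\gamma(G)\le(C\lambda)^{m-1}Y(G)$, which completes the proof of Proposition 12. ∎

## 7. Proofs of Theorems 1 and 2

Each step of a path contributes $C/(k^2\bar d)$ in Proposition 11 and $C\lambda^2\bar d^{\,2}$ in Proposition 12. Their product is at most $C/d$. Combining these propositions with Proposition 4 and Lemma 6,
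$$\frac{\operatorname{Var}Y}{\mathbb EY^2}\le C\sum_{m=3}^{M-1}\kappa_m\,md\Big(\frac Cd\Big)^{m-1}+Ckn\Big(\frac Cd\Big)^{M-1}+Ce^{-n/2}.$$
Since $\kappa_3=1$ and $\kappa_m\le d$, the sum is $O(1/d)$. For large $d_0$ we have $(C/d)^{M-1}\le d^{-(M-1)/2}\le n^{-3}$. Therefore $\operatorname{Var}Y\le(C/d)\,\mathbb EY^2$. Substituting $\mathbb EY^2=\operatorname{Var}Y+(\mathbb EY)^2$ proves Theorem 1. ∎

For Theorem 2, take $d=d_1+d_2$ and $k=d_1$. The law of $G(n,d_1)\oplus G(n,d_2)$ has density $Y/\mathbb EY$ with respect to $G(n,d)$. The distance is therefore $\frac12\mathbb E|Y/\mathbb EY-1|\le Cd^{-1/2}$. Enlarging $C$ covers $d<d_0$. ∎

## 8. Proof of Theorem 3

It suffices to construct a nested pair whose marginals are within $o(1)$ of uniform in total variation. Maximal couplings then correct the marginals.

Suppose first that $d_2\to\infty$ and $n-d_1\to\infty$. Take a uniform partition of $K_n$ into regular graphs $G_1,G_2,G_3$ of degrees $d_1$, $d_2-d_1$ and $n-1-d_2$. By Theorem 2, both $G_1\cup G_2$ and $G_2\cup G_3$ are asymptotically uniform. So $G_1\subseteq G_1\cup G_2$ is the required pair.

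By passing to subsequences, taking complements and discarding trivial cases, it remains to treat fixed degrees $1\le k<d$ with $d\ge3$. Here $Y$ is not concentrated. We remove its fluctuations by reweighting short cycles. Constants may now depend on $d$.

**The pairing model.** Give each vertex $d$ points, and match all points uniformly. For $j=0,1,2$, let $\mathbb P_j$ be the uniform law on pairings together with an ordered list of $j$ of their $k$-factors. Put
$$\mu_\ell=\frac{(d-1)^\ell}{2\ell},\qquad\eta_\ell=\Big(\frac{-1}{d-1}\Big)^\ell.$$
We use two results of Adler and Haber [1, Section 4]. First, in the pairing model,
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}\to\exp\sum_{\ell\ge1}\mu_\ell\eta_\ell^2.\tag{12}$$
Second, pairs of factors sharing exactly $\sigma$ points contribute at most $32\exp(-cn(\sigma/n-k^2/d)^2)$ to this ratio.

Thus $\sigma/n\to k^2/d$ in $\mathbb P_2$-probability. When $\sigma/n=k^2/d+o(1)$, Stirling's formula shows that the point sets covered by the factors have density at most $e^{o(n)}$ with respect to independent uniform $k$-subsets at all vertices. By Hoeffding's inequality, the empirical distribution of the overlaps at vertices therefore converges to that of two independent $k$-subsets.

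**Short cycles.** The membership indicators of two distinct points in a uniform $k$-subset of a $d$-set have transition matrix
$$\Gamma=\frac1{d-1}\begin{pmatrix}d-k-1&k\\ d-k&k-1\end{pmatrix},$$
indexed by $\{0,1\}$. For a cyclic word $b\in\{0,1\}^\ell$, put $q(b)=\prod_i\Gamma(b_i,b_{i+1})$. Then $\sum_bq(b)=\operatorname{tr}\Gamma^\ell=1+\eta_\ell$.

Under $\mathbb P_j$, condition on which factors cover each point. Points of each type are then matched uniformly, independently for different types. The expected number of rooted oriented $\ell$-cycles with membership words $b^1,\dots,b^j$ tends to $(d-1)^\ell\prod_iq(b^i)$.

The usual factorial-moment argument [16] shows that the numbers of unrooted cycles with the various patterns converge to independent Poisson variables. Indeed, the expectations for disjoint cycles factor asymptotically. A union containing intersecting cycles has more edges than vertices, and contributes $O(1/n)$.

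**The reweighting.** Fix $\ell_0\ge3$ and $L$, and call a cycle *short* if its length is at most $\ell_0$. Let $\alpha_\ell=q(1,\dots,1)<1$. Given a pairing and a factor $F$, assign a short $\ell$-cycle the weight
$$\begin{cases}0,&\ell\le2,\\ 1,&\ell\ge3\text{ and the cycle lies in }F,\\ \dfrac{1-\alpha_\ell}{1+\eta_\ell-\alpha_\ell},&\text{otherwise.}\end{cases}$$
The denominator is positive. If $k\ge2$, a word with exactly one zero has $q>0$. If $k=1$, the all-zero word does. For $\ell\ge3$, the sum of these weights against $q$ is exactly $1$.

Give the pair the product of its cycle weights, or weight zero if there are more than $L$ short cycles. Sample a pair with probability proportional to this weight. The result is a nested pair of simple graphs $F\subseteq G$. We examine its marginals, letting first $n\to\infty$ and then $L\to\infty$.

*The marginal of $G$.* Let $\widetilde Y(G)$ be the total weight of the factors of $G$. The marginal has density proportional to $\widetilde Y$ with respect to $G(n,d)$. By the Poisson limits and monotone convergence, the $\mathbb P_j$-expectation of the product of the $j$ factor weights tends to
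$$A_j=\exp\sum_{\ell\le\ell_0}\mu_\ell\big(1_{\ell\ge3}-(1+\eta_\ell)^j\big)\qquad(j=1,2).$$
The same formula with $j=0$ gives the limiting probability that the pairing is simple. By (12),
$$\frac{\mathbb E_{G(n,d)}\widetilde Y^2}{(\mathbb E_{G(n,d)}\widetilde Y)^2}\to\frac{A_0A_2}{A_1^2}\exp\sum_{\ell\ge1}\mu_\ell\eta_\ell^2=\exp\sum_{\ell>\ell_0}\frac1{2\ell(d-1)^\ell}.$$
The right side tends to $1$ as $\ell_0\to\infty$. So this marginal can be made arbitrarily close to uniform.

*The marginal of $F$.* Under $\mathbb P_1$, the factor is uniform given that it is simple. Condition on a simple $F$ with $x\le L$ short cycles. The remaining points are matched uniformly. For $1\le i<\ell_0$, the graph $F$ has $nk(k-1)^{i-1}+O(1)$ oriented paths of length $i$, uniformly in $F$.

A cycle not contained in $F$ consists of such paths, or single vertices, joined by new edges. The same factorial-moment calculation therefore shows that the numbers of these cycles are asymptotically independent Poisson variables with means $\mu_\ell(1+\eta_\ell-\alpha_\ell)$, uniformly in $F$.

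The conditional expected weight is thus $\psi(L-x)+o(1)$, for a function $\psi$ that increases to a finite positive limit. It is zero if $x>L$. The number $x$ of short cycles in $G(n,k)$ is tight. Hence the marginal of $F$ tends to uniform as $n\to\infty$ and then $L\to\infty$.

Choosing $\ell_0$, then $L$, then $n$ large makes both marginals arbitrarily close to uniform. This proves Theorem 3. ∎
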